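\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\newtheorem*{thm*}{Theorem}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{nota}[thm]{Notations}

\newcommand{\rem}{\smallskip\noindent\textit{Remark.}\ }
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\C}{\mathbb C}
\newcommand{\T}{\mathbb T}
\newcommand{\OC}{\mathcal O}
\newcommand{\HC}{\mathcal H}
\newcommand{\UC}{\mathcal U}
\newcommand{\m}{\mathfrak m}
\newcommand{\n}{\mathfrak n}
\newcommand{\rbar}{\overline\rho_{\mathfrak m}}
\DeclareMathOperator{\Sh}{Sh}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Spl}{Spl}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ext}{Ext}
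\DeclareMathOperator{\ind}{c-Ind}
\DeclareMathOperator{\rec}{rec}
\DeclareMathOperator{\res}{res}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Bun}{Bun}

\begin{document}

\title{Non-Eisenstein cohomology of unitary Shimura varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a compact Shimura variety attached to a hermitian space of any signature, or of Harris--Taylor type, and for any prime $\ell$, we prove that the $\ell$-adic cohomology localized at a maximal ideal with absolutely irreducible residual Galois representation is torsion free and concentrated in the middle degree. No generic auxiliary prime is assumed to exist. More generally, compact or not, we bound the degrees in which a maximal ideal occurs by the multiplicities of its Galois representation over the $\ell$-th cyclotomic extension.
\end{abstract}

\maketitle
\tableofcontents

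\section{Introduction}

It has been known since Matsushima's formula and the computation of $(\mathfrak g,K)$-cohomology that tempered representations contribute to the complex cohomology of a compact Shimura variety only in the middle degree. A folklore conjecture, cf.\ \cite{emerton}, \cite{cg} and the introduction of \cite{ct}, predicts the same for cohomology modulo $\ell$ localized at a \emph{non-Eisenstein} maximal ideal $\m$ of the Hecke algebra, that is, one whose Galois representation $\rbar$ is absolutely irreducible.

For unitary Shimura varieties, $\ell$-adic Hodge theory gives results under conditions on $\ell$ and on the weight or the level at $\ell$, cf.\ \cite{ls}, \cite{eg}. The most effective approach is rather to cut the variety along its Newton strata at an auxiliary prime $p$. Suppose that $p$ is totally split in the CM field $F$ and \emph{generic}: at each place above $p$ the Frobenius eigenvalues of $\rbar$ satisfy $\alpha_i/\alpha_j\neq p$ for $i\neq j$. Then only the ordinary stratum contributes, and the vanishing follows. This is the theorem of Boyer \cite{boyer1}, Caraiani--Scholze \cite{cs1,cs2} and Koshikawa \cite{kos2}, extended to other groups in \cite{hl}, \cite{dhkz} and \cite{yz}. Two obstacles separate it from the conjecture.
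\begin{itemize}
\item[(a)] An irreducible $\rbar$ need not have a generic prime. If $\zeta_\ell\in F$, for instance, generic means that the eigenvalues are distinct, and in the $4$-dimensional irreducible representation of an extraspecial group of order $32$ no element has this property.
\item[(b)] One would like to deform $\rbar$ until generic primes appear. But the classes to be ruled out may be torsion and need not move with the weight, and the vanishing theorem would have to hold uniformly in the deformation and in $p$.
\end{itemize}

\noindent -- On (a), the results we know of concern the Harris--Taylor varieties, of signature $(1,n-1)$. For irreducible $\rbar$, Koshikawa \cite{kos1} obtains vanishing outside a range around the middle degree. He obtains the conjecture itself for $n\le 3$, in some other low ranks under an extra assumption, and when $\rbar(\Gal_{F(\zeta_\ell)})$ contains a regular semisimple element. Boyer \cite{boyer2} obtains it under supplementary hypotheses.

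\noindent -- On (b), A'Campo, Hevesi, Thorne and Whitmore \cite{achtw} show for $U(m,m)$ that an explicit Hecke operator at $p$ kills the cohomology below the middle degree at every level prime to $p$. Their operator contains a constant which is divisible by $\ell$ when $p\equiv1 \bmod \ell$, and it is these primes that we shall use.

\medskip

In this article we prove the conjecture for the compact unitary Shimura varieties of \S\ref{s-shimura}, for all $n$ and all $\ell$. There $F$ is a CM field containing an imaginary quadratic field, and the group is either attached to a hermitian space over $F$, of any signature, or is one of the groups of Harris and Taylor. Write $d$ for the dimension and $h(\m)$ for the largest multiplicity of an irreducible constituent of the restriction of $\rbar$ to $F(\zeta_\ell)$. If $\rbar$ is absolutely irreducible then $h(\m)=1$. Definition \ref{d-dh} gives explicit integers $d=d_1\geq d_2\geq\cdots\geq d_n=0$.

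\begin{thm*}[cf.\ theorem \ref{t-main} and corollary \ref{c-conj}]
At any neat level $I$, with $h=h(\m)$,
$$H^i(\Sh_I,\overline\F_\ell)_\m=0\ \text{ for } i<d_h,\qquad H^i_c(\Sh_I,\overline\F_\ell)_\m=0\ \text{ for } i>2d-d_h .$$
If $\Sh_I$ is compact and $\rbar$ is absolutely irreducible, the localized cohomology is concentrated in degree $d$, and with $\ell$-adic coefficients it is torsion free.
\end{thm*}

The proof deals with the two obstacles as follows.
\begin{itemize}
\item[(a)] We add Taylor--Wiles primes, allowing eigenvalues of any multiplicity as in Thorne \cite{thorne}. We patch, as in \cite{cg} and \cite{scholze2}, but only the lowest non-zero homology group. Its numbers of generators and relations do not grow with the number of primes, so by Krull's theorem almost all the diamond operators are non-trivial at some point of its support. At this point inertia provides cocharacters of the monodromy group with weights $0$ and $1$, and they are numerous enough to separate the eigenvalues. No Selmer group is computed, so no adequacy condition is needed.
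\item[(b)] Following the method of \cite{kos2} and \cite{achtw}, we produce a universal polynomial in the Hecke operators at $p$ which kills the cohomology modulo $\ell$ in low degrees, for all levels and all totally split $p\equiv 1\bmod 8\ell$. It therefore vanishes at the point found in (a), which is a contradiction.
\end{itemize}
The idea of escaping from a degenerate residual image through a non-maximal prime of characteristic $\ell$ goes back to Skinner and Wiles \cite{sw}.

As an application, on a Harris--Taylor variety a class at distance $s$ from the middle degree forces $\rbar$ to have $s+1$ constituents which are twists of one another by powers of the cyclotomic character, cf.\ corollary \ref{c-ht}. This is a weak form modulo $\ell$ of the shape of an Arthur parameter.

\section{Notations about Hecke algebras of $GL_n(K)$}\label{s-local}

Throughout, $k$ is a finite field of characteristic $\ell$ and Hecke algebras have coefficients in $W=W(k)$. Frobenius elements are geometric and correspond to uniformizers.

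In this section $K$ is a non-archimedean local field of characteristic zero with uniformizer $\varpi$. Its residue field has $q\equiv1\bmod \ell^N$ elements, with $N\geq3$. We fix a square root $q^{1/2}\in1+\ell\Z_\ell$, a cyclic group $\Delta$ of order $\ell^N$, and a character $\theta:K^\times\to\Delta$ with $\theta(\varpi)=1$ and $\theta(\OC_K^\times)=\Delta$.

\begin{nota}
For $0<a<n$, let $P$ be the standard parabolic subgroup with Levi $M=GL_a\times GL_{n-a}$. We write
\begin{itemize}
\item $U=GL_n(\OC_K)$, and $U_0\subset U$ for the parahoric subgroup attached to $P$;
\item $U_1\subset U_0$ for the kernel of $\theta\circ\det$ on the upper left block;
\item $M_i=U_i\cap M(K)$.
\end{itemize}
\end{nota}

The Satake isomorphism identifies
$$Z:=\HC(GL_n(K),U)=W[x_1^{\pm1},\dots,x_n^{\pm1}]^{S_n}$$
with a subring of
$$A:=\HC(M(K),M_0)=W[x_1^{\pm1},\dots,x_n^{\pm1}]^{S_a\times S_{n-a}}.$$
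The map $[M_1mM_1]\mapsto [M_0mM_0]\,\theta(\det m_1)$, for $m=(m_1,m_2)$, identifies $\HC(M(K),M_1)$ with $A[\Delta]$.

\begin{lemma}\label{l-jacquet}
For $i=0,1$, the rule $[M_imM_i]\mapsto\delta_P(m)^{1/2}[U_imU_i]$, for $m$ positive with respect to $P$, extends to an algebra homomorphism $\HC(M(K),M_i)\to\HC(GL_n(K),U_i)$. For $\pi$ admissible in characteristic zero, $\pi^{U_i}$ is isomorphic, as an $\HC(M(K),M_i)$-module, to the $M_i$-invariants of the normalized Jacquet module of $\pi$.
\end{lemma}

\begin{proof}
By \cite[6.12, 7.9]{bk} it is enough to see that $[U_izU_i]$ is invertible over $W$, where $z=\mathrm{diag}(\varpi1_a,1_{n-a})$. Let $U^+$ be the pro-unipotent radical of $U_0$ and $V$ a smooth $W[GL_n(K)]$-module. On $V^{U_i}=(V^{U^+})^{M_i}$ our operator is the restriction of $[U^+zU^+]$, which commutes with $M_0$. Up to a power of $q$, the latter is $z$ followed by the averaging map $V^{zU^+z^{-1}}\to V^{U^+}$. These two groups are the inverse images in $U$ of the unipotent radicals of two opposite parabolic subgroups of $GL_n(\F_q)$, so the averaging map is bijective by Howlett--Lehrer \cite{howlett}.
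\end{proof}

\begin{coro}\label{c-param}
Let $\pi$ be an irreducible $\overline\Q_\ell$-representation, and $\xi$ a character of $A[\Delta]$ occurring in $\pi^{U_1}$. The supercuspidal support of $\pi$ consists of characters $\chi_1,\dots,\chi_n$ such that $\xi_{|A}$ is evaluation at $(\chi_i(\varpi))_i$. On $\OC_K^\times$ we have $\chi_i=\xi\circ\theta$ for $i\le a$ and $\chi_i=1$ for $i>a$.
\end{coro}

\begin{proof}
The Jacquet module has a subquotient $(\pi_1\otimes\xi\theta\det)\otimes\pi_2$, with $\pi_1\otimes\pi_2$ unramified of Satake parameter $\xi_{|A}$.
\end{proof}

Let $\res$ be the inclusion of $U$-invariants into $U_0$-invariants and $\tr$ the trace in the other direction. For $f\in A$ and $J\subset\{1,\dots,n\}$ with $a$ elements, $f_J$ denotes $f$ with the variables indexed by $J$ put in the first $a$ places. Set
$$R_1=\prod_{i\le a<j}(x_i-x_j),\qquad R_q=\prod_{i\le a<j}(qx_i-x_j),$$
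and write $\prod_{i\le a<j}(x_i\otimes1-1\otimes x_j)=\sum_s f_s\otimes f'_s$ in $A\otimes_WA$.

\begin{lemma}\label{l-identities}
On the invariants of any $W[GL_n(K)]$-module, $\res$ and $\tr$ are $Z$-linear, and for $f\in A$
$$\tr\circ(R_1f)\circ\res=\sum_J(R_qf)_J\in Z,\qquad \sum_s f_s\circ\res\circ\tr\circ f'_s=R_q .$$
\end{lemma}

\begin{proof}
These are identities between finite sums of double cosets, so we may check them on a complex unramified principal series $\pi$ with generic parameter. By lemma \ref{l-jacquet}, $\pi^{U_0}$ is a sum of lines indexed by the $J$, with $f$ acting by $f_J$. This gives $Z$-linearity.

Let $\epsilon_J$ be the projectors onto these lines. Macdonald's formula, cf.\ \cite{macdonald} or \cite{hkp}, says that $\tr\circ\epsilon_J\circ\res=(R_q/R_1)_J$, whence the first identity. The $(J,J')$ entry of the left side of the second is
$$\epsilon_J\circ\res\circ\tr\circ\epsilon_{J'}\cdot\prod_{i\in J,\ j\notin J'}(x_i-x_j).$$
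The product vanishes unless $J=J'$, and then the entry is $(R_q/R_1)_J(R_1)_J$.
\end{proof}

The next statement is a variant of \cite[proposition 5.9]{thorne} for complexes, valid for every $\ell$.

\begin{prop}\label{p-parahoric}
Let $C$ be a complex of $k[GL_n(K)]$-modules such that $H^i(C^U)$ and $H^i(C^{U_0})$ are finite dimensional. Let $\n\subset A$ be a maximal ideal with residue field $k$ and $R_1\notin\n$, and put $\n_Z=\n\cap Z$. Then $\res$, followed by the projection $\epsilon$ onto the localization, is an isomorphism
$$H^i(C^U)_{\n_Z}\longrightarrow H^i(C^{U_0})_\n .$$
\end{prop}

\begin{proof}
As $q\equiv1$, we also have $R_q\notin\n$. The polynomials $\prod_{i\le a}(X-x_i)$ and $\prod_{i>a}(X-x_i)$ are coprime modulo $\n$. By Hensel's lemma $Z\to A/\n^t$ is therefore surjective for all $t$, so the image of $\epsilon\circ\res$ is stable under $A$. By the second identity of lemma \ref{l-identities} this image contains $R_q\cdot H^i(C^{U_0})_\n$, which is everything.

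Now choose $f\in A$ congruent to $1$ modulo a large power of $\n$, and lying in a large power of each other maximal ideal above $\n_Z$. It acts as $\epsilon$ on $H^i(C^{U_0})_{\n_Z}$. Exactly one subset $J$ gives the point $\n$, so $\sum_J(R_qf)_J\equiv R_q\not\equiv0$ modulo $\n$. By the first identity, $\tr\circ R_1\circ\epsilon\circ\res$ is invertible on $H^i(C^U)_{\n_Z}$.
\end{proof}

\section{Unitary Shimura varieties and Galois representations}\label{s-shimura}

Let $F=F^+E$ be a CM field, with $E$ imaginary quadratic and $F^+$ totally real. Let $B$ be a central simple $F$-algebra of degree $n\ge2$ with an involution $\sharp$ of the second kind. Define $G/\Q$ by
$$G(R)=\{g\in(B\otimes_\Q R)^\times:\ gg^\sharp\in R^\times\},$$
and let $G_1$ be the kernel of the similitude character. Write $(a_\tau,b_\tau)$ for the signature at a real place $\tau$ of $F^+$. We assume that
\begin{itemize}
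\item either $B=M_n(F)$, with arbitrary signatures;
\item or $G$ is one of the groups of \cite[I.7]{ht}, for which $B$ is a division algebra and the signatures are $(1,n-1),(0,n),\dots,(0,n)$.
\end{itemize}
For a neat compact open subgroup $I=\prod_q I_q$ of $G(\A^\infty)$, we write $\Sh_I$ for the complex Shimura variety, of PEL type and of dimension $d=\sum_\tau a_\tau b_\tau$. We leave aside the case $d=0$ and that of the modular curves ($n=2$, $F^+=\Q$, $G_1$ isotropic), in which our results are immediate. Any boundary of the minimal compactification then has codimension at least $2$.

\begin{nota}
Let $S$ be a finite set of primes containing $\ell$, the primes at which $F$ or $B$ ramifies, and those at which $I$ is not hyperspecial. Let $\Spl$ be the set of places of $F$ above the primes $q\notin S$ which split in $E$. For such a $q=uu^c$ we have
$$G(\Q_q)\simeq\Q_q^\times\times\prod_{w|u}GL_n(F_w).$$
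We denote by $\T^S$ the tensor product of the spherical Hecke algebras of all these factors $GL_n(F_w)$. Each $w\in\Spl$ has a Hecke polynomial $P_w\in\T^S[X]$, with roots $q_w^{(n-1)/2}x_i$. The places $w$ and $w^c$ give the same factor, with inverse parameters.
\end{nota}

\begin{defin}\label{d-dh}
Let $\mathcal B$ be the set of families $b=(\nu_\tau)_\tau$ of sequences of rational numbers $1\ge\nu_{\tau,1}\ge\dots\ge\nu_{\tau,n}\ge0$, with sum $a_\tau$, in which each value occurs a number of times divisible by its denominator. Put
$$d(b)=\sum_\tau\sum_{i<j}(\nu_{\tau,i}-\nu_{\tau,j}).$$
Then $d_h$ is the minimum of $d(b)$ over the $b$ all of whose denominators are at most $h$.
\end{defin}

Thus $d_1=d$ and $d_n=0$. In the Harris--Taylor case $d_h=n-h$ for $1\le h\le n$.

We recall two known results.

\begin{thm}\label{t-galois}
Let $\pi$ be a cohomological cuspidal automorphic representation of $G(\A)$, and let $\iota:\overline\Q_\ell\simeq\C$. There is a continuous semisimple $r:\Gal_F\to GL_n(\overline\Q_\ell)$ such that, for all $w\in\Spl$, whether $\pi_w$ is ramified or not,
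$$(r_{|W_{F_w}})^{ss}\simeq\iota^{-1}\rec\bigl(\pi_w\otimes|\det|^{(1-n)/2}\bigr)^{ss}.$$
\end{thm}

This combines base change, which is \cite[theorem A.1]{shin} in the first case and \cite[VI.1.1, VI.2.1]{ht} in the second, with \cite{mw} and \cite[theorem 1.1]{caraiani}. The deduction is that of \cite[theorem 2.3.3]{acc}. It is the only place where the restriction on $B$ is used.

Call $I$ \emph{small} if it is contained in a principal congruence subgroup, of level at least $3$ and prime to $\ell$, for the symplectic embedding of $G$.

\begin{thm}[Scholze]\label{t-scholze}
Let $I$ be small, of the form $\Z_q^\times\times\prod I_w$ but not necessarily hyperspecial at the primes below $\Spl$, and put $\HC=\bigotimes\HC(GL_n(F_w),I_w)$. There are finitely many pairs $(\pi,\iota)$ as in theorem \ref{t-galois} such that the annihilator $\mathfrak i\subset\HC$ of $\bigoplus\iota^{-1}(\pi^{\infty,\ell})^{I^\ell}$ satisfies
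$$\mathfrak i^{2d+1}H^*(\Sh_I,k)=\mathfrak i^{2d+1}H_c^*(\Sh_I,k)=0 .$$
\end{thm}

\begin{proof}
We explain how this is read off from \cite[theorem IV.3.1]{scholze1}. The variety $\Sh_I$ is a disjoint union of locally symmetric varieties for $G_1$, each stable under $\HC$, and that theorem applies to them. It concerns the full Hecke algebra away from $\ell$. It implies that the annihilator of finitely many classes of the completed cohomology $\widetilde H^*_c(k)$ contains the annihilator of finitely many spaces of holomorphic cusp forms, of scalar weight as large as we wish. In large weight such forms generate cohomological cuspidal representations of $G(\A)$.

The terms $H^s(I_\ell,\widetilde H^t_c(k))$ of the Hochschild--Serre spectral sequence are finite dimensional, they are represented by cocycles with finitely many values, and they vanish unless $0\le t\le2d$. This gives the claim for $H^*_c$. For $H^*$, use Poincar\'e duality and add the contragredients of the $\pi$.
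\end{proof}

In particular, a maximal ideal $\m\subset\T^S$ occurring in $H^*(\Sh_I,k)$ or $H_c^*(\Sh_I,k)$ has a semisimple representation $\rbar$ of $\Gal_F$, unramified at $w\in\Spl$ with characteristic polynomial of Frobenius $P_w\bmod\m$. (To reduce to small $I$, shrink it and enlarge $S$.) We enlarge $k$ so that $|k|\geq n$, so that it is the residue field of $\m$, and so that it is a splitting field for every subgroup of the image of $\rbar$.

\begin{defin}
We write $h(\m)$ for the largest multiplicity of an irreducible constituent of $\rbar|_{\Gal_{F(\zeta_\ell)}}$.
\end{defin}

\rem As $F(\zeta_\ell)/F$ is cyclic, Clifford theory shows that an irreducible representation of $\Gal_F$ has multiplicity free restriction. It also shows that two irreducible representations whose restrictions share a constituent differ by a power of the cyclotomic character. So $h(\m)$ is the largest number of constituents of $\rbar$, counted with multiplicity, which are such twists of one another.

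\section{Newton strata and uniform annihilation}\label{s-newton}

Fix $1\le h<n$. Call an $n$-tuple $(\alpha_i)$ in a field of characteristic $\ell$ \emph{$h$-singular} if $h+1$ of the $\alpha_i^{n!}$ are equal. The $h$-singular tuples form a closed subset of affine space, stable under $S_n$ and defined over $\F_\ell$. It is therefore the zero locus of the ideal
$$\mathfrak s_h\subset\F_\ell[X_1,\dots,X_n]^{S_n}$$
of the symmetric polynomials vanishing on it. For $f\in\mathfrak s_h$ and $P$ monic of degree $n$, we write $f(P)$ for the value of $f$ at the roots of $P$.

\begin{prop}\label{p-uniform}
Let $f\in\mathfrak s_h$. There is an integer $c$, depending only on $G$, $\ell$ and $f$, with the following property. For every prime $p\notin S$ totally split in $F$ with $p\equiv1\bmod8\ell$, and every neat $I$ which is hyperspecial at $p$,
$$\Bigl(\prod_{w|p}f(P_w)\Bigr)^c\,H^i(\Sh_I,k)=0\qquad\text{for all }i<d_h .$$
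\end{prop}

The proof occupies the rest of this section. We take coefficients in $\overline\F_\ell$ and fix $p^{1/2}\in1+\ell\Z_\ell$. We have $G_{\Q_p}=\mathbb G_m\times\prod_vGL_n$, with one factor for each $v|p$ in $F^+$, and the Newton strata are indexed by $\mathcal B$. The group $G_b$ attached to $b\in\mathcal B$ is a product of $\mathbb G_m$ and of groups $GL_m(D)$, one for each slope of each $\nu_\tau$. The degree of the division algebra $D$ is the denominator of the slope.

Let $\mathcal M_b$ be the compactly supported cohomology of the local Shimura variety of $b$ at infinite level. It is a complex of smooth representations of $G(\Q_p)\times G_b(\Q_p)$ with cohomology in degrees $[0,2d]$. We use the following results.

\begin{itemize}
\item[(M)] \emph{Mantovan's formula}, cf.\ \cite[theorem 7.1]{kos2} in the compact case and \cite{hl} in general. The complex $\varinjlim_{I_p}R\Gamma_c(\Sh_{I^pI_p},\overline\F_\ell)$ has a $G(\Q_p)$-equivariant filtration indexed by $\mathcal B$, with graded parts
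$$\mathcal M_b\otimes^{\mathbb L}_{\HC(G_b(\Q_p))}V_b\,[2d(b)],$$
up to twisting by a character of $G_b(\Q_p)$. Here $V_b$ is the partially compactly supported cohomology of the Igusa variety. By Artin vanishing it lies in degrees $\le d(b)$, cf.\ \cite{hl}.

\item[(FS)] Cf.\ \cite[IX.3, IX.5.2, IX.7]{fs} and \cite[\S\S3--4]{kos2}. Let $\mathcal Z$ be the ring of invariant functions on the space of $L$-parameters of $G_{\Q_p}$ over $\Z_\ell$. It acts on the category of sheaves on $\Bun_G$, commuting with Hecke functors and with extension of scalars. In particular it maps to the $\Z_\ell$-Bernstein centres of $G(\Q_p)$ and of the $G_b(\Q_p)$. For $I_p$ pro-$p$, the complex $\mathcal M_b^{I_p}$ is, up to shift and twist, the stalk at $b$ of a Hecke functor applied to $\ind_{I_p}^{G(\Q_p)}\overline\F_\ell$, compatibly with the Hecke algebra of $I_p$.

\item[(HKW)] Cf.\ \cite[theorem 1.0.3]{hkw}. On an irreducible $\overline\Q_\ell$-representation of $G(\Q_p)$ or $G_b(\Q_p)$, the ring $\mathcal Z$ acts by evaluation at the usual semisimplified parameter. For $G_b$ each block of this parameter is twisted by an unramified character.
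\end{itemize}

Let $\Sigma$ be the set of semisimple $\overline\Q_\ell$-parameters $\varphi$ such that some component $\varphi_v$ contains
$$\rho_0\oplus\rho_0(1)\oplus\dots\oplus\rho_0(t-1),\qquad \rho_0\text{ irreducible},\quad t\dim\rho_0>h .$$
Let $\mathfrak a\subset\mathcal Z$ be the ideal of the functions vanishing on $\Sigma$. Since $\Sigma$ is stable under duality, (HKW) shows that the image of $\mathfrak a$ in the Bernstein centre of $G(\Q_p)$ is stable under the involution induced by $g\mapsto g^{-1}$. So we need not distinguish left from right actions, or a representation from its contragredient.

\begin{lemma}\label{l-kill}
If $b$ has a denominator larger than $h$, then $\mathfrak a$, acting through $G(\Q_p)$, kills every $H^j(\mathcal M_b)$.
\end{lemma}

\begin{proof}
The group $G_b$ has a factor $GL_m(D)$ with $\deg D>h$. A cuspidal representation of $GL_{m'}(D)$ has the same parameter as its Jacquet--Langlands transfer, which is essentially square integrable on $GL_{m'\deg D}(\Q_p)$. So every irreducible $\overline\Q_\ell$-representation of $G_b(\Q_p)$ has its parameter in $\Sigma$, and is killed by $\mathfrak a$.

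The Hecke algebras of $G_b(\Q_p)$ over $\Z_\ell$ are torsion free, and irreducible representations separate their elements. Hence $\mathfrak a$ maps to zero in the $\Z_\ell$-Bernstein centre of $G_b(\Q_p)$, and kills the cohomology of the stalk at $b$ of any sheaf on $\Bun_G$. We conclude by (FS).
\end{proof}

\begin{lemma}\label{l-low}
Put $c_0=(2d+1)^2|\mathcal B|$. Acting through the spherical Hecke algebra at $p$, the ideal $\mathfrak a^{c_0}$ kills $H^i(\Sh_I,\overline\F_\ell)$ for $i<d_h$.
\end{lemma}

\begin{proof}
Consider the graded part of index $b$ in (M). If all denominators of $b$ are at most $h$, it lies in degrees at most
$$2d+d(b)-2d(b)\le2d-d_h .$$
Otherwise, filtering $\mathcal M_b$ by its truncations, lemma \ref{l-kill} shows that $\mathfrak a^{2d+1}$ kills its cohomology. So $\mathfrak a^{(2d+1)|\mathcal B|}$ kills $\varinjlim H^j_c(\Sh_{I^pI_p})$ for $j>2d-d_h$. By Poincar\'e duality it kills $H^t:=\varinjlim H^t(\Sh_{I^pI_p})$ for $t<d_h$.

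For the hyperspecial $I_p$ we have the Hochschild--Serre spectral sequence
$$\Ext^s_{G(\Q_p)}\bigl(\ind_{I_p}^{G(\Q_p)}\overline\F_\ell,H^t\bigr)\Longrightarrow H^{s+t}(\Sh_I,\overline\F_\ell).$$
The Bernstein centre acts on it in the same way through either argument, and through the first it acts by spherical Hecke operators. At most $2d+1$ terms contribute to degree $i<d_h$, all with $t<d_h$.
\end{proof}

\begin{proof}[Proof of proposition \ref{p-uniform}]
Fix a Frobenius element in $W_{\Q_p}$ and let $\alpha_1,\dots,\alpha_n$ be its eigenvalues in $\varphi_v$. With indeterminates $Y_1,\dots,Y_h$, form
$$\Theta_v=\prod_{(i_0,\dots,i_h)}\ \prod_{(j_1,\dots,j_h)}\ \sum_{s=1}^hY_s\bigl(\alpha_{i_s}^{n!}-p^{j_sn!}\alpha_{i_0}^{n!}\bigr),$$
where the indices $i_s$ are distinct and $|j_s|<n$. The coefficients of $\Theta_v$ are symmetric in the $\alpha_i$, so they generate an ideal $\mathfrak b_v$ of $\mathcal Z$. The tamely ramified parameters form an open and closed subset, cf.\ \cite[VIII.1.3]{fs}; let $e^{\rm tame}\in\mathcal Z$ be its idempotent.

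A tame irreducible $\rho_0$ is induced from a character of the unramified extension of degree $\dim\rho_0$, so its Frobenius eigenvalues all have the same $n!$-th power. Hence, for tame $\varphi\in\Sigma$, one of the linear factors of some $\Theta_v$ vanishes. This proves
$$e^{\rm tame}\prod_v\mathfrak b_v\subset\mathfrak a .$$

In the spherical Hecke algebra, $e^{\rm tame}$ becomes $1$ and the $\alpha_i$ become the Satake parameters. Since $p^{1/2}\equiv1$, modulo $\ell$ these are the roots of $P_w$ for one of the two places $w|v$. Moreover $\Theta_v\bmod\ell$ does not depend on $p$, and the common zeros of its coefficients are exactly the $h$-singular tuples. By the Nullstellensatz there is $c_1$, independent of $p$, such that $f^{c_1}$ lies in the ideal they generate. By lemma \ref{l-low} we can take $c=c_0c_1$.
\end{proof}

\section{Cohomology at Taylor--Wiles levels}\label{s-tw}

From now on $I$ is small and $\m$ occurs in $H^*(\Sh_I,k)$. We let $i_0$ be the lowest degree in which it occurs, and put
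$$b_0=\dim H^{i_0}(\Sh_I,k)_\m,\qquad b_1=\dim H^{i_0+1}(\Sh_I,k)_\m .$$

\begin{defin}
A \emph{Taylor--Wiles datum} of level $N\ge3$ is a finite set $Q\subset\Spl$ of places with distinct residue characteristics and $q_w\equiv1\bmod\ell^N$, together with, for each $w\in Q$,
\begin{itemize}
\item a Frobenius element $\sigma_w\in W_{F_w}\subset\Gal_F$;
\item an eigenvalue $\alpha_w$ of $\rbar(\sigma_w)$, of multiplicity $a_w<n$.
\end{itemize}
\end{defin}

We apply \S\ref{s-local} to $F_w$ with $a=a_w$, the uniformizer being the image of $\sigma_w$ under class field theory. We choose $\tau_w$ in the inertia group whose image under $\theta$ is a generator $\delta_w$ of $\Delta_w$. In $A_w[X]$ we have $P_w=P_w'P_w''$, where $P'_w$ involves the first $a_w$ variables.

\begin{nota}
We write
\begin{itemize}
\item $I_0(Q)$ and $I_1(Q)$ for the levels obtained by replacing $U$ by $U_0$, resp.\ $U_1$, at each $w\in Q$, and $\Delta_Q=\prod_w\Delta_w$ for their quotient;
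\item $\T_Q$ for the algebra obtained from $\T^S$ by replacing $Z_w$ by $A_w[\Delta_w]$ for $w\in Q$;
\item $\n\subset\T_Q$ for the maximal ideal above $\m$ modulo which $\delta_w=1$ and $P'_w=(X-\alpha_w)^{a_w}$ for all $w\in Q$;
\item $T_Q$ for the image of $\T_Q$ in $\End H^*(\Sh_{I_1(Q)},k)_\n$, a finite local $k$-algebra;
\item $M_Q$ for the $k$-dual of $H^{i_0}(\Sh_{I_1(Q)},k)_\n$, a $T_Q$-module.
\end{itemize}
\end{nota}

Note that $P'_w$ and $P''_w$ are coprime modulo $\n$.

\begin{prop}\label{p-presentation}
Whatever $Q$ is, $M_Q$ is non-zero and there is an exact sequence
$$k[\Delta_Q]^{b_1}\longrightarrow k[\Delta_Q]^{b_0}\longrightarrow M_Q\longrightarrow0 ,$$
with $\dim_k M_Q\otimes_{k[\Delta_Q]}k=b_0$.
\end{prop}

\begin{proof}
Let $X$ be the Shimura domain. Let $C$ be the complex of singular cochains of $G(\Q)\backslash(X\times G(\A^\infty))$, where $G(\A^\infty)$ has the discrete topology. A neat level acts freely on this space, and its invariants in $C$ compute the cohomology of the Shimura variety. Applying proposition \ref{p-parahoric} at each $w\in Q$ in turn gives
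$$H^i(\Sh_{I_0(Q)},k)_\n\simeq H^i(\Sh_I,k)_\m\qquad\text{for all }i .$$

For $m$ diagonal and positive, $U_0mU_0/U_0$ and $U_1mU_1/U_1$ have a common system of representatives. So the inclusion $C^{I_0(Q)}\subset C^{I_1(Q)}$ is $\T_Q$-linear, and we get a spectral sequence
$$H^s\bigl(\Delta_Q,H^t(\Sh_{I_1(Q)},k)_\n\bigr)\Longrightarrow H^{s+t}(\Sh_{I_0(Q)},k)_\n .$$
As $\Delta_Q$ is an $\ell$-group, the lowest $t$ which occurs is $i_0$. The terms of low degree then give $\dim M_Q\otimes_{k[\Delta_Q]}k=b_0$ and $\dim\mathrm{Tor}_1^{k[\Delta_Q]}(M_Q,k)\le b_1$. These are the numbers of generators and relations of a minimal presentation over the local ring $k[\Delta_Q]$.
\end{proof}

We use determinants in the sense of Chenevier \cite{chenevier}. An $n$-dimensional determinant $D$ of a group $\Gamma$ over a ring $R$ attaches a characteristic polynomial to every element of $R[\Gamma]$, compatibly with extension of scalars. We say that $z\in R[\Gamma]$ is \emph{null} if $z\gamma$ has characteristic polynomial $X^n$ for every $\gamma\in\Gamma$.

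\begin{prop}\label{p-det}
There are an ideal $\mathfrak j_Q\subset T_Q$ with $\mathfrak j_Q^{(2d+1)(n!)^{|Q|}}=0$, and a continuous $n$-dimensional determinant $D_Q$ of $\Gal_F$ over $T_Q/\mathfrak j_Q$ lifting that of $\rbar$, such that the following hold.
\begin{itemize}
\item[(i)] If $w\in\Spl$ and $w,w^c\notin Q$, every Frobenius element at $w$ has characteristic polynomial $P_w$.
\item[(ii)] For $w\in Q$ there is a polynomial $\varepsilon_w$ of degree less than $n$ over $T_Q/\mathfrak j_Q$ with two properties. Its reduction, evaluated at $\rbar(\sigma_w)$, is the projector onto the generalized $\alpha_w$-eigenspace. With $e_w=\varepsilon_w(\sigma_w)$, the elements
$$e_w^2-e_w,\qquad e_w\tau_w-\tau_we_w,\qquad\bigl(\tau_w-\delta_we_w-(1-e_w)\bigr)^n$$
are null.
\end{itemize}
\end{prop}

\begin{proof}
Apply theorem \ref{t-scholze} at level $I_1(Q)$. Let $\mathfrak i'\subset\T_Q$ be the intersection of the kernels of the finitely many characters $\xi:\T_Q\to\overline\Q_\ell$ occurring in the resulting representations $\pi$. The spherical operators act on each $\pi$ by scalars. For $w\in Q$ we have $\dim\pi_w^{U_1}\le n!$, because $U_1$ contains the pro-unipotent radical of an Iwahori subgroup. So the $(n!)^{|Q|}$-th power of $\mathfrak i'$ lies in $\mathfrak i$, and $\mathfrak j_Q=\mathfrak i'T_Q$ is nilpotent with the stated exponent.

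Each $\xi$ has a Galois representation $r_\xi$, by theorem \ref{t-galois}. By corollary \ref{c-param} the ring $\T_Q/\mathfrak i'$ is then finite over $W$. Let $T'$ be its localization at $\n$; it is reduced and flat over $W$, and it surjects onto $T_Q/\mathfrak j_Q$. The Frobenius elements in (i) are dense in $\Gal_F$. So the determinant of the product of the $r_\xi$, over the points $\xi$ of $T'$, is defined over $T'$, cf.\ \cite[example 2.32]{chenevier}. It satisfies (i), and it suffices to prove (ii) over $T'$.

Let $\varepsilon_w\in T'[X]$ be the polynomial of degree less than $n$ which is $1$ modulo $P'_w$ and $0$ modulo $P''_w$. By corollary \ref{c-param}, the constituents of $r_\xi|_{W_{F_w}}$ are characters $\chi_1,\dots,\chi_n$. For $i\le a_w$ we have $\chi_i(\tau_w)=\xi(\delta_w)$, and the $\chi_i(\sigma_w)$ are the roots of $\xi(P'_w)$. For $j>a_w$ we have $\chi_j(\tau_w)=1$, and the $\chi_j(\sigma_w)$ are the roots of $\xi(P''_w)$.

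For such $i$ and $j$, the unit $(\chi_i/\chi_j)(\sigma_w)$ has residue different from $1$, whereas $q_w\equiv1$. So $\chi_i/\chi_j$ is neither trivial nor the cyclotomic character or its inverse, and there is no non-split extension between $\chi_i$ and $\chi_j$. Hence $r_\xi|_{W_{F_w}}$ is the direct sum of two corresponding pieces, and $r_\xi(e_w)$ is the projector onto the first. The three elements of (ii) are thus killed by every $r_\xi$, so they are null.
\end{proof}

\section{A deformation with large monodromy}\label{s-patch}

Put $h=h(\m)$ and $H=\rbar(\Gal_{F(\zeta_\ell)})$. Let $H'\subset H$ be the subgroup generated by the elements of order prime to $\ell$. Let $\mathcal P$ be the set of pairs $(g,\alpha)$, where $g\in H$ is non-scalar of order prime to $\ell$ and $\alpha$ is an eigenvalue of $g$. For $\mathbf p=(g,\alpha)$, let $\overline e_{\mathbf p}$ be the projector onto the $\alpha$-eigenspace of $g$.

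\begin{lemma}\label{l-residual}
There is a non-commutative polynomial $\Psi$ over $k$ such that every eigenvalue of $\Psi\bigl((\overline e_{\mathbf p})_{\mathbf p\in\mathcal P}\bigr)$ has multiplicity at most $h$.
\end{lemma}

\begin{proof}
The quotient $H/H'$ is an $\ell$-group. By Green's theorem \cite[theorem 8.11]{navarro}, an irreducible $k[H']$-module occurs in exactly one irreducible $k[H]$-module, and occurs in it once. So $k^n=\bigoplus V_i^{m_i}$ as an $H'$-module, with the $V_i$ irreducible and distinct, and $m_i\le h$.

An element of order prime to $\ell$ is a linear combination of its spectral projectors. So the unital algebra generated by the $\overline e_{\mathbf p}$ is the image of $k[H']$, which is $\prod\End(V_i)$. As $|k|\geq n$, it contains an element with distinct eigenvalues on $\bigoplus V_i$.
\end{proof}

Put $\beta=\binom{b_1}{b_0}$ and $\mathcal J=\mathcal P\times\{0,1,\dots,\beta\}$. We say that $j=(\mathbf p,s)\in\mathcal J$ has \emph{type} $\mathbf p$. The extension $F(\zeta_{\ell^N})/F(\zeta_\ell)$ has $\ell$-power degree, so $H'\subset\rbar(\Gal_{F(\zeta_{\ell^N})})$. Places of degree one over $\Q$ have density one, and almost all of them lie in $\Spl$. By Chebotarev's theorem there is therefore, for each $N\ge3$, a Taylor--Wiles datum
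$$Q_N=(w_{j,N})_{j\in\mathcal J}$$
of level $N$ such that $(\rbar(\sigma_{w_{j,N}}),\alpha_{w_{j,N}})$ is the type of $j$. The number $|Q_N|=|\mathcal J|$ does not depend on $N$.

Fix a non-principal ultrafilter $\UC$ on the integers $N\geq 3$. Let $\mathbf T$ be the ultraproduct of the $T_{Q_N}$. It is a local ring with residue field $k$, and it contains the elements $\delta_j=(\delta_{w_{j,N}})_N$.

\begin{prop}\label{p-patch}
There are a local domain $R$ with residue field $k$, and a local homomorphism of $k$-algebras $\Phi:\mathbf T\to R$, such that the following hold.
\begin{itemize}
\item[(i)] If $t=(t_N)\in\mathbf T$ and there is $c$ with $t_N^cM_{Q_N}=0$ for all $N$, then $\Phi(t)=0$.
\item[(ii)] For each $\mathbf p\in\mathcal P$ there is $j$ of type $\mathbf p$ such that $\Phi(\delta_j)$ has infinite order.
\end{itemize}
\end{prop}

\begin{proof}
Let $\Lambda=k[[y_j:j\in\mathcal J]]$, with maximal ideal $\mathfrak y$. Setting $y_j=\delta_{w_{j,N}}-1$ identifies $k[\Delta_{Q_N}]$ with $\Lambda/(y_j^{\ell^N})_j$. Lift the presentation of proposition \ref{p-presentation} to a $b_0\times b_1$ matrix $A_N$ with entries in $\mathfrak y$. As $\Lambda$ is compact, the $A_N$ have a limit $A_\infty$ along $\UC$. Let $M_\infty$ be its cokernel; it is non-zero.

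For each $s$ we have $M_\infty/\mathfrak y^s=M_{Q_N}/\mathfrak y^s$, as quotients of $(\Lambda/\mathfrak y^s)^{b_0}$, for $\UC$-almost all $N$. These modules are finite. Taking limits along $\UC$, we get a $\Lambda$-linear action of $\mathbf T$ on each of them, and hence on $M_\infty$.

The image $T_\infty$ of $\mathbf T$ in $\End_\Lambda(M_\infty)$ is a finite $\Lambda$-algebra. The maximal ideal of $\mathbf T$ acts nilpotently on $M_\infty/\mathfrak y$, which has dimension $b_0$. So $T_\infty$ is local with residue field $k$.

The support of $M_\infty$ in $\mathrm{Spec}\,\Lambda$ is defined by the $\beta$ minors of size $b_0$ of $A_\infty$. By Krull's height theorem it contains a prime $\mathfrak q$ of height at most $\beta$. Such a prime contains at most $\beta$ of the variables $y_j$, so for each type it misses at least one of the $\beta+1$ variables of that type.

Let $R$ be the quotient of $T_\infty$ by a prime above $\mathfrak q$. An element $t$ as in (i) is nilpotent in $T_\infty$, hence zero in $R$. In a local domain of characteristic $\ell$, an element $1+y$ with $y$ non-zero and in the maximal ideal has infinite order. This gives (ii).
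\end{proof}

For a number field $L$, write $\Gamma_L$ for the ultrapower of the abstract group $\Gal_L$. The identities defining a determinant each involve finitely many elements. So the $D_{Q_N}$ define a determinant of $\Gamma_F$ over $\mathbf T/\mathbf j$, where $\mathbf j$ is the ultraproduct of the $\mathfrak j_{Q_N}$. The ideal $\mathbf j$ is nilpotent, because $|Q_N|$ is constant, so $\Phi$ kills it.

We obtain a determinant $D$ of $\Gamma_F$ over $R$. Its reduction is the determinant of the representation $(g_N)\mapsto\lim_\UC\rbar(g_N)$. Let $\Omega$ be an algebraic closure of the fraction field of $R$. By \cite[theorem 2.12]{chenevier}, $D$ is the determinant of a semisimple representation
$$\rho:\Gamma_F\longrightarrow GL_n(\Omega).$$
Let $\mathbf G$ be the Zariski closure of its image.

\begin{prop}\label{p-torus}
The group $\mathbf G$ contains a torus whose weights on $\Omega^n$ have multiplicity at most $h$.
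\end{prop}

\begin{proof}
(a) \emph{Cocharacters.} If $z\in R[\Gamma_F]$ is null then $\rho(z)=0$. Indeed, on each irreducible constituent $z\gamma$ is nilpotent for all $\gamma$, so has trace zero, and Burnside's theorem applies.

For $\mathbf p\in\mathcal P$, choose $j$ as in proposition \ref{p-patch}(ii) and put $\delta=\Phi(\delta_j)$. The sequences $(\tau_{w_{j,N}})_N$ and $(e_{w_{j,N}})_N$ define elements $\tau_{\mathbf p}\in\Gamma_F$ and $e_{\mathbf p}\in R[\Gamma_F]$, and $e_{\mathbf p}$ acts residually by $\overline e_{\mathbf p}$. By proposition \ref{p-det}(ii), $e=\rho(e_{\mathbf p})$ is an idempotent commuting with $\rho(\tau_{\mathbf p})$, and the semisimple part of $\rho(\tau_{\mathbf p})$ is $\delta e+(1-e)$. As $\delta$ has infinite order,
$$\lambda_{\mathbf p}:t\longmapsto te+(1-e)$$
is a cocharacter of $\mathbf G$. Its weights on $\Omega^n$ are $0$ and $1$.

Let $\mathbf G'$ be the subgroup generated by the images of the $\mathbf G$-conjugates of the $\lambda_{\mathbf p}$. It is closed, connected and normal in $\mathbf G$. So it acts semisimply on $\Omega^n$, and it is reductive. Fix a maximal torus $\mathbf S\subset\mathbf G'$ and write
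$$\Omega^n=\bigoplus_\nu L(\nu)^{m_\nu},$$
where $L(\nu)$ is the irreducible $\mathbf G'$-module of highest weight $\nu$.

\smallskip
(b) \emph{We have $m_\nu\le h$.} Put $x=\Psi((e_{\mathbf p})_{\mathbf p})\in R[\Gamma_F]$, with $\Psi$ as in lemma \ref{l-residual}. The characteristic polynomial of $x$ lies in $R[X]$, and the roots of its reduction have multiplicity at most $h$. Reducing in the integral closure of $R$ in $\Omega$, we see that the same is true of its roots in $\Omega$. On the other hand each $\rho(e_{\mathbf p})$, and hence $\rho(x)$, lies in the algebra spanned by $\mathbf G'(\Omega)$. So $\rho(x)$ acts in the same way on the $m_\nu$ copies of $L(\nu)$, and has an eigenvalue of multiplicity at least $m_\nu$.

\smallskip
(c) \emph{Each $\nu$ which occurs is minuscule.} The argument is the one used by Serre \cite{serre} for Hodge--Tate modules with two weights. Let $\gamma$ be a root of $\mathbf G'$. One of the cocharacters generating $\mathbf G'$ has non-trivial image in the simple factor of the adjoint group to which $\gamma$ belongs. Conjugate it into $\mathbf S$. The Weyl orbit of $\gamma$ spans the roots of this factor, so after a further conjugation we get a cocharacter $\lambda$ of $\mathbf S$, with weights $0$ and $1$, such that $\langle\gamma,\lambda\rangle\ne0$. Both $\nu$ and $\nu-\langle\nu,\gamma^\vee\rangle\gamma$ are weights of $\Omega^n$, so
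$$|\langle\nu,\gamma^\vee\rangle\langle\gamma,\lambda\rangle|\le1 .$$
Hence $|\langle\nu,\gamma^\vee\rangle|\le1$ for every root $\gamma$.

It follows, in any characteristic, that the weights of $L(\nu)$ are the Weyl conjugates of $\nu$, each with multiplicity one. Different $L(\nu)$ thus have no weight in common. The weight multiplicities of $\mathbf S$ are therefore the $m_\nu$, and (b) concludes.
\end{proof}

\section{Proof of the vanishing conjecture}\label{s-proof}

\begin{thm}\label{t-main}
Let $\ell$ be any prime and $I$ any neat level. Let $\m$ be a maximal ideal of $\T^S$ occurring in $H^*(\Sh_I,k)$ or $H^*_c(\Sh_I,k)$, and put $h=h(\m)$. Then
$$H^i(\Sh_I,k)_\m=0\ \text{ for }i<d_h,\qquad H^i_c(\Sh_I,k)_\m=0\ \text{ for }i>2d-d_h .$$
\end{thm}

\begin{proof}
Poincar\'e duality replaces $\rbar$ by a twist of its dual, which has the same $h$. So it suffices to prove the first assertion. By the Hochschild--Serre spectral sequence, passing to an open normal subgroup of $I$ and enlarging $S$ cannot raise the lowest degree $i_0$ in which $\m$ occurs. We may therefore assume that $I$ is small. Suppose that $i_0<d_h$, so that $h<n$, and keep the notations of \S\ref{s-patch}.

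\smallskip
(a) \emph{A non-singular element.} Distinct characters of a torus have distinct $n!$-th powers. By proposition \ref{p-torus}, the identity component $\mathbf G^\circ$ thus contains an element whose eigenvalues are not $h$-singular. Choose $f\in\mathfrak s_h$ which does not vanish at them. We view $f$ as a function on $GL_n$, through the characteristic polynomial.

Let $L$ be the Galois closure of $F(\zeta_{8\ell})$ over $\Q$, and let $\gamma_1,\dots,\gamma_m$ represent $\Gal_F\backslash\Gal_\Q$. The subgroup $\Gamma_L$ is normal in $\Gamma_\Q$ and has finite index in $\Gamma_F$. Let $\mathbf H$ be the Zariski closure of the image of
$$\Gamma_L\longrightarrow GL_n(\Omega)^m,\qquad g\longmapsto\bigl(\rho(\gamma_sg\gamma_s^{-1})\bigr)_s .$$
Each projection maps $\mathbf H^\circ$ onto $\mathbf G^\circ$, so its composite with $f$ is a non-zero function on $\mathbf H^\circ$. As $\mathbf H^\circ$ is irreducible, the product of these $m$ functions is non-zero. There is therefore $g=(g_N)\in\Gamma_L$ such that
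$$u:=\prod_{s=1}^mf\bigl(\rho(\gamma_sg\gamma_s^{-1})\bigr)\neq0 .$$

\smallskip
(b) \emph{The contradiction.} The determinant $D_{Q_N}$ factors through $\Gal(L_N/F)$, for some finite Galois extension $L_N/\Q$ containing $L$. By Chebotarev's theorem there is a prime $p_N\notin S$, not below $Q_N$ and unramified in $L_N$, which has $g_N$ as a Frobenius element in $\Gal(L_N/\Q)$. It splits completely in $F$ and is congruent to $1$ modulo $8\ell$. The $\gamma_sg_N\gamma_s^{-1}$ are Frobenius elements at the $m$ places of $F$ above it. Put
$$t_N=\prod_{w|p_N}f(P_w)\in T_{Q_N}.$$
By proposition \ref{p-det}(i) we have $\Phi((t_N)_N)=u$.

Apply proposition \ref{p-uniform} at level $I_1(Q_N)$ and in degree $i_0<d_h$. It gives $t_N^cM_{Q_N}=0$, with $c$ independent of $N$. By proposition \ref{p-patch}(i) we get $u=0$, contradicting (a).
\end{proof}

\begin{coro}\label{c-conj}
Suppose that $\Sh_I$ is compact. Let $\OC$ be the ring of integers of a finite extension of $W[1/\ell]$. Let $V$ be the local system attached to a continuous representation of $I_\ell$ on a finite free $\OC$-module, for instance to a lattice in an algebraic representation of $G$. Let $\m$ occur in $H^*(\Sh_I,V)$, and suppose that $\rbar$ is absolutely irreducible, or more generally that $h(\m)=1$. Then $H^i(\Sh_I,V)_\m=0$ for $i\ne d$, and $H^d(\Sh_I,V)_\m$ is free over $\OC$.
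\end{coro}

\begin{proof}
Let $\overline V$ be the reduction of $V$. It becomes constant on a Galois cover $\Sh_{I'}$ obtained by shrinking $I_\ell$. By the Hochschild--Serre spectral sequence $\m$ occurs in $H^*(\Sh_{I'},k)$, so $\rbar$ exists. As $d_1=d$, theorem \ref{t-main} and the same spectral sequence give $H^i(\Sh_I,\overline V)_\m=0$ for $i<d$. Applying this to the dual of $V$ gives the vanishing for $i>d$. We conclude by the long exact sequence for multiplication by a uniformizer and Nakayama's lemma.
\end{proof}

\begin{coro}\label{c-ht}
Let $\Sh_I$ be a Harris--Taylor variety, of dimension $n-1$, and let $s\ge0$. If $H^{n-1\pm s}(\Sh_I,k)_\m\neq0$, then $\rbar$ has $s+1$ irreducible constituents, counted with multiplicity, which are twists of one another by powers of the cyclotomic character.
\end{coro}

\begin{proof}
Here $d_h=n-h$, so theorem \ref{t-main} gives $s\le h(\m)-1$. Now apply the remark at the end of \S\ref{s-shimura}.
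\end{proof}

\rem The shape of Arthur parameters suggests that these twists can be taken to be consecutive; we do not prove this. When $\Sh_I$ is not compact, theorem \ref{t-main} with $h=1$ gives the two one-sided vanishing statements of \cite{cs2} without their genericity hypothesis. They give concentration in degree $d$ whenever the cohomology of the Borel--Serre boundary vanishes at $\m$.

\end{document}
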